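\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Hy}{{\mathbb H}}
\newcommand{\cC}{{\mathcal C}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Non-proper complete minimal hypersurfaces of bounded curvature embedded in $\R^{n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A complete connected minimal surface embedded in $\R^3$ with bounded curvature is proper. We show that this fails in $\R^{n+1}$ for every $n\geq3$. We construct complete embedded minimal hypersurfaces which accumulate on a hyperplane and whose second fundamental form is $O\big(\omega(|x|)\,|x|^{-(n-2)/(n-1)}\big)$, where $\omega$ diverges as slowly as we please. For $n=3,4,5$ this is optimal: without the factor $\omega$, the same bound forces properness, whatever the topology. In particular, the critical decay rate for the embedded Calabi-Yau problem in $\R^4$ is $|x|^{-1/2}$, and the topological hypothesis in the properness theorem of Aryan, McWeeney and Tinaglia cannot be removed.
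\end{abstract}

\noindent{\it Mathematics Subject Classification:} Primary 53A10, Secondary 49Q05, 53C42

\section{Introduction}

The embedded Calabi-Yau problem asks when a complete, connected, embedded minimal hypersurface has to be proper. In $\R^3$ either of two hypotheses is enough: finite topology, by Colding and Minicozzi~\cite{cm}, or bounded curvature, by Rosenberg~\cite{ro}. See~\cite{mr1} for a common generalization. The answer depends on the ambient space. Coskunuzer~\cite{cos} found a non-proper plane in $\Hy^3$, and Rodr\'\i guez and Tinaglia~\cite{rt} found non-proper planes in $\Hy^2\times\R$ whose sheets accumulate on totally geodesic planes.

Much less is known in Euclidean spaces of higher dimension. In~\cite{am}, Aryan and McWeeney constructed non-proper examples in a slab of $\R^{n+1}$, $n\geq3$. These have unbounded curvature. In the positive direction, Aryan, McWeeney and Tinaglia~\cite{amt} proved that a complete connected minimal hypersurface $\Sigma$ embedded in $\R^4$ is proper if it has bounded curvature and $b_2(\Sigma;\Z_2)<\infty$. This leaves the question of whether bounded curvature alone suffices, as it does in $\R^3$. We answer it in the negative, and we find the curvature condition that takes its place.

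Throughout the paper, $A$ is the second fundamental form, a point of $\R^{n+1}=\R^n\times\R$ is written $x=(y,t)$, and
\[
a=\frac{n-2}{n-1}.
\]

\begin{theorem}\label{th:ex}
Let $n\geq3$ and let $\omega:[0,\infty)\to[1,\infty)$ be nondecreasing and unbounded. There is a complete connected minimal hypersurface $\Sigma$ embedded in $\{t>0\}\subset\R^{n+1}$, whose closure is $\Sigma\cup\{t=0\}$, and such that
\[
|A|(x)\leq C\,\omega(|x|)\,(1+|x|)^{-a}\qquad\text{for all }x\in\Sigma .
\]
In particular, there are non-proper complete embedded minimal hypersurfaces of $\R^{n+1}$ whose curvature is bounded and tends to zero as $|x|\to\infty$.
\end{theorem}

\begin{theorem}\label{th:pr}
Let $3\leq n\leq5$. A complete, connected, injectively immersed minimal hypersurface of $\R^{n+1}$ with $|A|(x)\leq C(1+|x|)^{-a}$ for some constant $C$ is proper.
\end{theorem}

For $n=2$ the exponent $a$ vanishes, and the statement of Theorem~\ref{th:pr} becomes Rosenberg's theorem. The restriction $n\leq5$ comes only from the stable Bernstein theorem. Our examples have infinite topology. We do not decide whether finite topology alone implies properness in $\R^4$.

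We call the hypersurfaces of Theorem~\ref{th:ex} {\em catenoidal-tower examples}. They consist of almost horizontal sheets joined by catenoidal necks. The difficulty is that the size of a neck is comparable to the gap it spans. Hence sheets that accumulate seem to require necks that shrink. We avoid this by using large necks to lift a sheet far above the one below it, in a remote region. Smaller, but still large, necks can then be inserted at saddle points of the lifted sheet. These lift the next sheet, and so on. A neck of size $b$ at distance $D$ lifts its sheet by about $b^{n-1}/D^{n-2}$ near the origin, and this is where the exponent $a$ comes from.

Gluing parallel sheets along necks that obey an electrostatic balancing law goes back to Traizet~\cite{tr}. In higher dimensions, catenoidal necks have been used by Fakhi and Pacard~\cite{fp}, Kaabachi and Pacard~\cite{kp}, Coutant~\cite{cou}, and in~\cite{am}. The top of each of our towers is modelled on the Costa-Hoffman-Meeks configuration. Splitting the equation into one problem for each neck is in the spirit of the inner-outer gluing method~\cite{dkw}.

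Section~\ref{sec:ex} contains the construction. In Section~\ref{sec:vol} we modify it to obtain proper examples of bounded curvature with arbitrarily fast volume growth. Theorem~\ref{th:pr} is proved in Section~\ref{sec:pr}.

\section{Catenoidal-tower examples}\label{sec:ex}

The construction depends on a small number $\tau>0$. In this section $c$ and $C$ are positive constants depending only on $n$. We write $o(1)$ for a quantity bounded by a function of $n$ and $\tau$ alone which tends to zero with $\tau$. In particular, all estimates are uniform over the necks and over the parameters introduced below.

We write the minimal surface equation as
\[
\Delta u=Q(u):=\frac{\nabla^2u(\nabla u,\nabla u)}{1+|\nabla u|^2},
\]
and we set $\Gamma(r)=r^{2-n}/(n-2)$. For a function on $\{|y|\geq2\}$, the norm of $C^{k,\kappa}_\delta$ is the supremum over $r\geq2$ of $r^\delta\|f(r\,\cdot)\|_{C^{k,\kappa}(\{1\leq|y|\leq2\})}$.

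\subsection{The necks}

The catenoid $\cC$ is given by $t=\pm h(|y|)$, where
\[
h(r)=\int_1^r(s^{2n-2}-1)^{-1/2}ds .
\]
Put $T=h(\infty)$ and $v_0=T-h$. Then $v_0=\Gamma+O(r^{4-3n})$, and this expansion can be differentiated. By the {\em core} of a hypersurface close to $\cC$ we mean its part in $\{|y|\leq2\}$. Fix a smooth rotationally invariant function $\beta\geq0$ on $\cC$, positive on the waist and supported in $\{|y|\leq3/2\}$.

Let $\mathcal E$ be the set of pairs $e=(e^+,e^-)$ of functions on $\R^n$ which vanish on $\{|y|\leq3\}$ and whose norm $\|e\|$ in $C^{0,1/2}_{n+1/2}$ is at most $\eta$. We give $\mathcal E$ the topology of locally uniform convergence. It is compact and convex, and its topology agrees with that of $C^{0,1/4}_{n-1/4}$.

\begin{lemma}\label{lem:neck}
If $\eta=\eta(n)$ is small, then each $e\in\mathcal E$ determines a hypersurface $\cC(e)$ with the following properties.
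\begin{enumerate}
\item Over $\{|y|\geq2\}$ it consists of two graphs $t=\pm T+v^\pm(y)$, with
\[
\Delta v^\pm-Q(v^\pm)=e^\pm,\qquad \|v^\pm\pm v_0\|_{C^{2,1/2}_{n-2}}\leq C\|e\| .
\]
\item Its core is $C\|e\|$-close in $C^{2,1/2}$ to the core of $\cC$.
\item Let $F(e)\in\R^n$ be the horizontal part of the integral of the outer conormal over the boundary of the core. If $F(e)=0$, the core is minimal.
\item The map $e\mapsto\cC(e)$ is $O(n)$-equivariant and continuous into $C^2_{\rm loc}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta=n-9/4\in(0,n-2)$ and $\kappa\in\{1/4,1/2\}$. The catenoid has two asymptotically Euclidean ends and $|A|^2=O(r^{-2n})$. Hence its Jacobi operator $J:C^{2,\kappa}_\delta(\cC)\to C^{0,\kappa}_{\delta+2}(\cC)$ is Fredholm of index zero.

We find the kernel by expanding in spherical harmonics. Let $N$ be the unit normal. In degree $0$ the solutions are spanned by $\langle\partial_t,N\rangle$ and $\langle x,N\rangle$. Their limits at the two ends are $(1,-1)$ and $(T,T)$, so no nonzero combination decays. In degree $1$, rotations grow, while horizontal translations give the positive decaying radial solution $r^{1-n}$. Comparison with this solution excludes decaying solutions of higher degree. Thus
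\[
\ker J=\{\langle\lambda,N\rangle\ |\ \lambda\in\R^n\}.
\]
By Green's formula the range of $J$ is $L^2$-orthogonal to $\ker J$. Therefore the functions $\beta\langle\lambda,N\rangle$ form a complement of the range.

Take a rotationally invariant field $X$ transverse to $\cC$ and equal to $\pm\partial_t$ for $|y|\geq3/2$. We look for $\lambda\in\R^n$ and $\varphi\in C^{2,\kappa}_\delta$ such that the mean curvature vector of $\cC+\varphi X$ is $\beta\langle\lambda,N_\varphi\rangle N_\varphi$ on the core, where $N_\varphi$ is its normal, and such that its ends solve the equations in item 1. We normalize by requiring that $\varphi\langle X,N\rangle$ be $L^2$-orthogonal to $\beta\ker J$. By the above, the implicit function theorem gives a unique small solution. It is equivariant, continuous in $e\in C^{0,\kappa}_{\delta+2}$, and has norm at most $C\|e\|$. By uniqueness, both values of $\kappa$ give the same solution. This proves items 2 and 4.

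On the ends, $\Delta\varphi$ has norm at most $C\|e\|$ in $C^{0,1/2}_{n+1/2}$, because $Q$ is of cubic order. The barrier $r^{2-n}-r^{3/2-n}$ and Schauder estimates give the bound in item 1. Finally, the first variation formula gives $\langle F(e),\lambda\rangle=\int\beta\langle\lambda,N_\varphi\rangle^2$, which is positive unless $\lambda=0$. This proves item 3.
\end{proof}

\subsection{The configuration}

There will be one sheet for each $k\in\Z$, with a reference height $t_k$. We take $t_k=2^k$ for $k\leq0$ and write $g_k=t_{k+1}-t_k$. The gaps $g_k$ with $k\geq0$ are defined below. {\em Layer} $k$ is the space between sheets $k$ and $k+1$.

A neck $i$ has a layer $k(i)$, a centre $y_i\in\R^n$, a size $b_i$ and a {\em charge} $q_i=b_i^{n-1}$. It belongs to the sheets $k(i)$ and $k(i)+1$. We write $l\sim i$ if $l\neq i$ and the two necks share a sheet. We also put $d_{il}=|y_i-y_l|$ and $r_i(y)=|y-y_i|$.

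A {\em ring} in layer $k$, with abscissa $w$ and radius $R$, consists of four necks of equal size centred at
\[
(w,R\cos\phi,R\sin\phi,0,\dots,0),\qquad \phi\in\tfrac{k\pi}4+\tfrac\pi2\Z .
\]
Consider four unit charges on a ring with abscissa $0$ and radius $1$. On a ring of an adjacent layer with abscissa $z$ and radius $\xi$, their potential is
\[
\Phi(\xi,z)=2\Gamma(\sqrt{P_-})+2\Gamma(\sqrt{P_+}),\qquad P_\pm=\xi^2\pm\sqrt2\,\xi+1+z^2 .
\]

The necks are grouped in {\em stages} $m=1,2,\dots$. Stage $m$ depends on two large numbers $B=B_m$ and $D=D_m$. We denote by $s_k$ the size of its necks in layer $k$. It contains the following necks.
\begin{itemize}
\item A {\em central neck} in layer $3m-1$, with centre $0$ and charge $\gamma B^{n-1}$.
\item A {\em cap}, which is one neck in layer $3m-2$, with centre $(D,0,\dots,0)$ and charge $\alpha B^{n-1}$.
\item A {\em top ring} in layer $k=3m-3$, with size $s_k=B$, radius $R_k=B/\tau$ and abscissa $w_k=D+z_kR_k$.
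\item A {\em lower ring} in each layer $k=3m-4,\dots,-m$, given recursively by
\[
R_k=\xi_kR_{k+1},\quad w_k=w_{k+1}+z_kR_{k+1},\quad
2Ts_k=\mu_k\,\Phi(\xi_k,z_k)\,\frac{s_{k+1}^{n-1}}{R_{k+1}^{n-2}} .
\]
\end{itemize}
The cap and the rings form a {\em tower}. The stage also contains a second tower, obtained by reflecting the first coordinate. For $k=3m-3,\,3m-2,\,3m-1$ we set $g_k=2T\mu_ks_k$.

Each stage has its own parameters $\mu_k,\xi_k,z_k,\alpha,\gamma$. Their ranges are
\[
\mu_k\in[\tfrac12,2],\quad \xi_k\in[\tfrac1{2\sqrt2},\tfrac1{\sqrt2}],\quad |z_k|\leq\tfrac1{2n},\quad \alpha\in[\tfrac{\alpha_*}2,2\alpha_*],\quad\gamma\in[\gamma_-,\gamma_+].
\]
Here $\alpha_*=2(2^{1-n/2}+2^{1-n})$, and $[\gamma_-,\gamma_+]\subset(0,\infty)$ is a fixed interval whose interior contains all the values of
\[
\gamma_*(\alpha)=2^{1-n}(2\alpha^2-8\alpha+32)/\alpha .
\]
The configuration is invariant under the finite group $\mathcal G\subset O(n)$ generated by the coordinate reflections and the exchange of the second and third coordinates.

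Put $\tau_k=s_k/R_k$. This equals $\tau$ for the top ring. For the lower rings, induction gives
\begin{equation}\label{eq:ratio}
c\,\tau_{k+1}^{n-1}\leq\tau_k\leq C\tau_{k+1}^{n-1},\qquad s_k\leq C\tau s_{k+1}.
\end{equation}
So the total charge of the stage is at most $CB^{n-1}$. The centres of the necks of a tower are within distance $2B/\tau$ of the centre of its cap.

Choose $\theta_m\in(0,\tau]$ smaller than all the ratios $s_k/B$ and $\tau_k$ of stage $m$, for all values of the parameters. These ratios do not depend on $B$ or $D$. We may assume that $\omega(r)\leq\log(3+r)$. Set $B_0=D_0=\theta_0=1$ and
\[
B_m=D_m^a\,\omega(D_m/2)^{-1/2}\qquad(m\geq1).
\]
As $D_m\to\infty$ we have $B_m\to\infty$, $B_m/D_m\to0$ and $B_m^{n-1}/D_m^{n-2}\to0$. Hence we can fix $D_1,D_2,\dots$ successively, independently of the parameters, so that
\begin{equation}\label{eq:scales}
\begin{gathered}
\theta_mB_m\geq \frac{B_{m-1}}\tau,\qquad D_m\geq \frac{D_{m-1}}\tau,\qquad \frac{B_m^{n-1}}{D_m^{n-2}}\leq\tau^m,\\
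\frac{B_m}{D_m}\leq\tau\,\theta_m\theta_{m-1}\frac{B_{m-1}}{D_{m-1}},\qquad\theta_m^2\,\omega(D_m/2)\geq1 .
\end{gathered}
\end{equation}
In particular, every neck has size at least $1$, and the centres in a tower of stage $m$ are within distance $2\tau D_m$ of the centre of its cap.

Call $l\sim i$ {\em foreign} to $i$ if the two necks do not lie in a common tower. A central neck shares no sheet with a neck of an earlier stage. Therefore foreign necks are at distance at least $D_m/2$, where $m$ is the later of their stages. If $i$ belongs to stage $m$, it follows from~\eqref{eq:scales} that
\begin{equation}\label{eq:foreign}
\sum_{l\text{ foreign to }i}q_l\Gamma(d_{il})\leq C\tau,\qquad
\sum_{l\text{ foreign to }i}q_l\,d_{il}^{1-n}\leq C(\tau\theta_m)^{n-1}.
\end{equation}
Combining this with~\eqref{eq:ratio} and the definition of the lower rings, we get
\begin{equation}\label{eq:sep}
b_i+b_l\leq C\tau\,d_{il}\quad(l\sim i),\qquad\qquad\sum_{l\sim i}q_l\Gamma(d_{il})\leq Cb_i .
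\end{equation}

We need one more property. Fix a sheet. For its necks put $\sigma_l=b_l/r_l$ and $\sigma=\max_l\sigma_l$. Then
\begin{equation}\label{eq:max}
\sum_l\sigma_l(y)^{n-1}\leq C\sigma(y)^{n-1}.
\end{equation}
Indeed, the sheet has at most one central neck and at most $16$ other necks from each stage. For the towers with $D_m\leq|y|/2$, the distance $r_l$ is comparable to $|y|$. By the first inequality in~\eqref{eq:scales}, the latest of these stages dominates their sum. For the towers with $D_m\geq2|y|$, the distance $r_l$ is comparable to $D_m$. By the fourth inequality, the earliest of these stages dominates. At most one stage remains.

\subsection{The sheets}

Choose values of the parameters and a $\mathcal G$-equivariant family of elements $e_i\in\mathcal E$, one for each neck. Fix a sheet $k$. In this subsection all sums run over the necks of that sheet. For such a neck $j$, define on $\{r_j\geq2b_j\}$
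\[
v_j(y)=b_j\,v^\pm\Big(\frac{y-y_j}{b_j}\Big),
\]
where $v^\pm$ comes from $\cC(e_j)$. The sign is $+$ if $k$ is the upper sheet of $j$, and $-$ if it is the lower one. Put
\[
\psi_j=t_k+\sum_{l\neq j}v_l,\qquad\mathring\psi_j=\psi_j-\psi_j(y_j).
\]
When both sheets of $j$ are involved we write $\psi_j^\pm$. By~\eqref{eq:scales} the series converge in $C^2_{\rm loc}$, uniformly in all the choices. By~\eqref{eq:sep}, on the ball $\{r_j\leq cb_j/\tau\}$ we have
\begin{equation}\label{eq:psi}
|\nabla\psi_j|\leq C\tau,\qquad b_j|\nabla^2\psi_j|\leq C\tau^2,\qquad b_j^{3/2}[\nabla^2\psi_j]_{1/2}\leq C\tau^{5/2}.
\end{equation}

Let $\zeta_j=\zeta(r_j/b_j)$, where $\zeta$ is a fixed cutoff equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$. On $\Omega_k=\bigcap_j\{r_j\geq2b_j\}$ define
\[
u_k=t_k+\sum_j\big(v_j-\zeta_j\mathring\psi_j\big).
\]
Note that
\begin{equation}\label{eq:near}
u_k=v_j+\psi_j(y_j)\qquad\text{for }2b_j\leq r_j\leq3b_j .
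\end{equation}

We distribute the nonlinear term $Q(u_k)$ among the necks by a partition of unity. Enumerate the necks of the sheet, and put
\[
M_0=0,\qquad M_j=\max_{l\leq j}\,(2\sigma_l/\sigma-1)_+,\qquad\chi_j=M_j-M_{j-1}.
\]
Then average the family $(\chi_j)$ over $\mathcal G$ to make it equivariant. With $\rho=\min_lr_l$, we have
\[
\chi_j\geq0,\qquad\sum_j\chi_j=1,\qquad|\nabla\chi_j|\leq C/\rho,\qquad\sigma\leq2\sigma_j\ \text{ on }{\rm supp}\,\chi_j .
\]
By~\eqref{eq:sep}, $\chi_j=1$ on $\{r_j\leq cb_j/\tau\}$. So the function
\[
E_j=\chi_jQ(u_k)-Q(v_j)+2\langle\nabla\zeta_j,\nabla\psi_j\rangle+\mathring\psi_j\,\Delta\zeta_j
\]
is defined on all of $\{r_j\geq2b_j\}$. By~\eqref{eq:near} it vanishes for $r_j\leq3b_j$, and we extend it by zero. Doing this on the two sheets of $j$, we obtain a pair of functions
\[
\widehat e_j^{\,\pm}(y)=b_j\,E_j^\pm(y_j+b_jy).
\]

\begin{lemma}\label{lem:sheet}
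We have $\|\widehat e_j\|\leq C\tau^{1/(2n)}$ for every $j$. If $\widehat e_j=e_j$ for every $j$, then every $u_k$ solves the minimal surface equation on $\Omega_k$.
\end{lemma}

\begin{proof}
Rescale so that $b_j=1$, and write $r=r_j$ and $\Lambda=\tau^{-1/n}$. On the annuli $\{r\leq|y-y_j|\leq2r\}$ with $r\leq\Lambda$ we have $\chi_j=1$, and~\eqref{eq:psi} gives
\[
|E_j|+r^{1/2}[E_j]_{1/2}\leq C\tau/r\leq C\Lambda^{-1/2}r^{-n-1/2}.
\]

Now let $y\in{\rm supp}\,\chi_j$ with $r\geq\Lambda$. We claim that $\rho\geq c\,r^{3-n}$ at $y$. This is clear if $\rho=r_j$. If $\rho=r_i$ with $i\neq j$, then $d_{ij}\leq2r$, so~\eqref{eq:sep} gives $b_i\geq c\,r^{2-n}$. On the other hand $b_i/\rho\leq\sigma\leq2/r$. The claim follows.

All the cutoffs $\zeta_l$ vanish on the ball of radius $\rho/4$ about $y$. By Lemma~\ref{lem:neck} and~\eqref{eq:max}, on that ball
\[
|\nabla u_k|+\rho|\nabla^2u_k|+\rho^{3/2}[\nabla^2u_k]_{1/2}\leq Cr^{1-n}.
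\]
Consequently
\[
|\chi_jQ(u_k)|\leq C\frac{r^{3-3n}}\rho\leq Cr^{-2n},\qquad
r^{1/2}[\chi_jQ(u_k)]_{1/2}\leq C\frac{r^{7/2-3n}}{\rho^{3/2}}\leq Cr^{-1-3n/2}.
\]
For two points of a dyadic annulus at distance larger than $\rho/4$, the same bound on the H\"older quotient follows from the first inequality and the claim. The term $Q(v_j)$ is bounded in $C^{0,1/2}_{3n-2}$. So for $r\geq\Lambda$,
\[
|E_j|+r^{1/2}[E_j]_{1/2}\leq Cr^{-n-1}\leq C\Lambda^{-1/2}r^{-n-1/2}.
\]
This proves the first statement.

If $\widehat e_j=e_j$ for all $j$, then
\[
\Delta v_j=\chi_jQ(u_k)+2\langle\nabla\zeta_j,\nabla\psi_j\rangle+\mathring\psi_j\Delta\zeta_j .
\]
In particular $v_l$ is harmonic on ${\rm supp}\,\zeta_j$ for $l\neq j$, and hence so is $\psi_j$. Thus $\Delta(v_j-\zeta_j\mathring\psi_j)=\chi_jQ(u_k)$. Summing over $j$ gives $\Delta u_k=Q(u_k)$.
\end{proof}

\subsection{Balancing}

Define the {\em height defect} and the {\em force} of a neck $i$ by
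\[
\delta_i=\psi_i^+(y_i)-\psi_i^-(y_i)-2Tb_i,\qquad F_i=q_iF(e_i).
\]
We need both to vanish. They are governed by the function
\[
G_i(y)=g_{k(i)}+\sum_{|k(l)-k(i)|=1}q_l\Gamma(r_l)\;-\;2\sum_{k(l)=k(i),\ l\neq i}q_l\Gamma(r_l).
\]

Suppose for the moment that $\widehat e_j=e_j$ for all $j$, so that $\|e_j\|=o(1)$. Wherever $\sigma_l=o(1)$, the function $v_l$ and its gradient agree with $\mp q_l\Gamma(r_l)$ and its gradient, up to a relative error $o(1)$. By~\eqref{eq:sep},
\begin{equation}\label{eq:delta}
\delta_i=G_i(y_i)-2Tb_i+o(1)b_i .
\end{equation}

To compute forces, let $U\subset\R^n$ be a ball with outer normal $\nu$. The horizontal flux of the graph of $u=u_k$ across $\partial U$ is
\[
\int_{\partial U}\Big(W\nu-\frac{\partial_\nu u}W\nabla u\Big)=\int_{\partial U}\Big(\frac12|\nabla u|^2\nu-\partial_\nu u\,\nabla u+O(|\nabla u|^4)\Big),
\]
where $W=\sqrt{1+|\nabla u|^2}$. For a potential $\sum_lp_l\Gamma(r_l)$, the quadratic part of this integral equals
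\[
|{\mathbb S}^{n-1}|\sum_{y_i\in U,\ y_l\notin U}p_ip_l\,\nabla\Gamma(r_l)(y_i).
\]
Let $I$ be a finite set of necks. Assume that, on every sheet containing a neck of $I$, the necks centred in $U$ are exactly those of $I$, and that $\sigma=o(1)$ on $\partial U$. The sheets are minimal. So by~\eqref{eq:near}, the sum of their fluxes across $\partial U$ is $\sum_{i\in I}F_i$. We obtain
\begin{equation}\label{eq:force}
-\frac1{|{\mathbb S}^{n-1}|}\sum_{i\in I}F_i=\sum_{i\in I}q_i\nabla G_i^I(y_i)+o(1)\sum_{\rm sheets}\int_{\partial U}\sigma^{2n-2}.
\end{equation}
Here $G_i^I$ is $G_i$ with the terms $l\in I$ omitted, and the last sum is over the sheets that contain a neck of $I$.

We now pair each parameter with one scalar quantity. By symmetry it is enough to consider the tower around $(D,0,\dots,0)$ and one neck in each of its rings. The force of a neck of a ring has only two components: an {\em axial} one, along the first coordinate axis, and a {\em radial} one. The force of a cap is axial, and the force of a central neck is zero.

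\medskip
\noindent{\it Lower rings.} Let $i$ be in a lower ring in layer $k$. By~\eqref{eq:scales} we have $g_k\leq CB_{m-1}=o(1)s_k$. By~\eqref{eq:ratio} and~\eqref{eq:foreign}, only the ring directly above contributes to $G_i$ and $\nabla G_i$ at leading order. Thus
\[
\delta_i=2Ts_k\big(\mu_k^{-1}-1+o(1)\big).
\]
Apply~\eqref{eq:force} to $I=\{i\}$ and the ball about $y_i$ of radius $s_k/\tau_{k+1}=o(1)R_k$. On its boundary $\sigma\leq C\tau_{k+1}$. Hence, in radial and axial components,
\[
-F_i=|{\mathbb S}^{n-1}|\,q_i\,\tau_{k+1}^{n-1}\big(\nabla\Phi(\xi_k,z_k)+o(1)\big).
\]
We have
\[
\partial_\xi\Phi=(\sqrt2-2\xi)P_-^{-n/2}-(\sqrt2+2\xi)P_+^{-n/2},\qquad
\partial_z\Phi=-2z\big(P_-^{-n/2}+P_+^{-n/2}\big).
\]
At $\xi=1/\sqrt2$ the derivative $\partial_\xi\Phi$ is negative. At $\xi=1/(2\sqrt2)$ it is positive, because there $P_+/P_-\geq5/2$ and $(5/2)^{3/2}>3$. We pair $\mu_k$ with $\delta_i$, $\xi_k$ with the radial force, and $z_k$ with the axial force.

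\medskip
\noindent{\it The three upper layers.} If $i$ is a central neck, a cap or a neck of a top ring, and $k=k(i)$, then~\eqref{eq:delta} gives
\[
\delta_i=2Ts_k\big(\mu_k-1+o(1)\big).
\]
We pair $\mu_k$ with $\delta_i$.

If $i$ is in a top ring, apply~\eqref{eq:force} to $I=\{i\}$ and the ball of radius $R_k/2$ about $y_i$. The main terms come from the cap and from the three other necks of the ring. Up to $o(1)$, the radial and axial components of $-F_i/(|{\mathbb S}^{n-1}|\,q_i\tau^{n-1})$ are
\[
\alpha_*-\alpha(1+z_k^2)^{-n/2}\qquad\text{and}\qquad-\alpha z_k(1+z_k^2)^{-n/2}.
\]
Note that $(1+z_k^2)^{n/2}<2$. We pair $\alpha$ with the radial force and $z_k$ with the axial force.

\medskip
\noindent{\it The whole tower.} Let $I$ be the tower, and let $U$ be the ball of radius $D/2$ about the centre of its cap. The error in~\eqref{eq:force} is $o(1)B^{2n-2}D^{1-n}$. By~\eqref{eq:ratio} and~\eqref{eq:scales}, so are the terms that involve a lower ring or a neck of another stage. What remains is the interaction of the cap and the top ring with their mirror images, and of the cap with the central neck. The axial component of~\eqref{eq:force} is therefore
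\[
\frac{B^{2n-2}}{D^{n-1}}\Big(\frac{2\alpha^2-8\alpha+32}{2^{n-1}}-\alpha\gamma+o(1)\Big)
=\frac{B^{2n-2}}{D^{n-1}}\,\alpha\big(\gamma_*(\alpha)-\gamma+o(1)\big).
\]
We pair $\gamma$ with the axial component of $\sum_{i\in I}F_i$.

\medskip
In this way each parameter $p$ is paired with a quantity $f_p$, which is a continuous function of all the parameters and all the $e_i$. Take $\tau$ small, and change the sign of $f_p$ if necessary. Then, whenever $\widehat e_j=e_j$ for all $j$, we have $f_p>0$ if $p$ is the left endpoint of its interval, and $f_p<0$ if it is the right endpoint.

Let $\mathcal K$ be the product of all the parameter intervals with the set of equivariant families $(e_i)$. It is compact and convex in the product topology. Consider the map that replaces each $e_i$ by $\widehat e_i$, and each parameter $p$ by the point of its interval nearest to $p+f_p$. By Lemma~\ref{lem:sheet} it sends $\mathcal K$ to itself. It is continuous, by Lemma~\ref{lem:neck} and the uniform convergence of the series. The Schauder-Tychonoff theorem provides a fixed point.

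At a fixed point we have $\widehat e_j=e_j$ for all $j$. By the sign conditions no parameter is an endpoint of its interval, and so $f_p=0$ for all $p$. Thus all height defects vanish, and so do the forces of all necks in rings. The force of each cap vanishes as well, because the total force of its tower does.

Dilate the core of $\cC(e_i)$ by $b_i$, and centre it at the point over $y_i$ with height $\frac12(\psi_i^++\psi_i^-)(y_i)$. It is minimal by Lemma~\ref{lem:neck}. By~\eqref{eq:near} and $\delta_i=0$, it joins the graphs of $u_{k(i)}$ and $u_{k(i)+1}$ smoothly. The graphs and the cores form an immersed minimal hypersurface $\Sigma$.

Every layer contains a neck, so $\Sigma$ is connected. Each sheet together with its cores is properly immersed, and crossing a core takes a length of at least $c$. Hence $\Sigma$ is complete.

\subsection{Embeddedness}

We first fill in the holes of the sheets. Extend $\widetilde v_j=v_j-\zeta_j\mathring\psi_j$ to $\{r_j\leq2b_j\}$ linearly along rays, with the value $\mp b_jv_0(2)/2$ at $y_j$. Then
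\begin{equation}\label{eq:sign}
c\,q_j(r_j+b_j)^{2-n}\leq\mp\widetilde v_j\leq C\,q_j(r_j+b_j)^{2-n},\qquad|\widetilde v_j|\leq(v_0(2)+o(1))\,b_j .
\end{equation}
The function $\widetilde u_k=t_k+\sum_j\widetilde v_j$ is a continuous extension of $u_k$ to $\R^n$.

Let $i$ be a neck of layer $k$. After rescaling, the graphs of $\widetilde u_{k+1}$ and $\widetilde u_k$ over its hole are $o(1)$-close in the Lipschitz norm to the cones
\[
t=\pm\big(h(2)+v_0(2)(2-r)/4\big),\qquad r\leq2 .
\]
The core of $\cC$ lies between these cones and meets them transversally along its boundary. Hence the interior of the core of $i$ lies strictly between the two graphs. The cores of one layer are pairwise disjoint. So $\Sigma$ is injectively immersed provided that
\begin{equation}\label{eq:order}
\widetilde u_k<\widetilde u_{k+1}\quad\text{on }\R^n,\text{ for every }k .
\end{equation}

Suppose first that $r_i(y)\leq b_i/\sqrt\tau$ for some neck $i$ of layer $k$. By~\eqref{eq:psi} and $\delta_i=0$, we have $\psi_i^+-\psi_i^-=(2T+o(1))b_i$ at $y$. By~\eqref{eq:sign},
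\[
\widetilde u_{k+1}(y)-\widetilde u_k(y)\geq(2h(2)-o(1))\,b_i>0 .
\]

Suppose now that $r_i(y)>b_i/\sqrt\tau$ for all necks $i$ of layer $k$. In the difference $\widetilde u_{k+1}-\widetilde u_k$, the constant $g_k$ and the terms from layers $k\pm1$ are positive. Only the terms from layer $k$ are negative. At most eight necks of this layer are not in lower rings, and they contribute $o(1)g_k$.

It remains to consider a lower ring of layer $k$, in any tower. Let $r$ be the distance from $y$ to its nearest centre. Its contribution is at most $Cs_k^{n-1}r^{2-n}$ in absolute value. The ring directly above it in the same tower contributes at least
\[
c\,s_{k+1}^{n-1}(r+R_{k+1})^{2-n}\geq c\,s_k\Big(\frac{R_{k+1}}{r+R_{k+1}}\Big)^{n-2}.
\]
The ratio of the first quantity to the second is at most $C(s_k/r+s_k/R_{k+1})^{n-2}=o(1)$. This proves~\eqref{eq:order}.

\subsection{Accumulation and curvature decay}

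For $k<0$, all necks of sheet $k$ lie in towers of stages $m\geq|k|$. By~\eqref{eq:scales} and~\eqref{eq:sign},
\begin{equation}\label{eq:low}
|\widetilde u_k-t_k|\leq C\tau^{|k|}\qquad\text{on }\{|y|\leq D_{|k|}/2\}\subset\Omega_k .
\end{equation}
So the sheets converge to $\{t=0\}$ as $k\to-\infty$, and by~\eqref{eq:order} we have $\Sigma\subset\{t>0\}$. In the same way, $|\widetilde u_{3m-2}-t_{3m-2}|\leq C\tau^m$ on $\{|y|\leq D_m/2\}$, and $t_{3m-2}\to\infty$. Thus a compact subset of $\{t>0\}$ meets only finitely many sheets and cores. It follows that $\Sigma$ is properly embedded in the open half-space, and that its closure in $\R^{n+1}$ is $\Sigma\cup\{t=0\}$.

Finally, let $x=(y,t)$ be a point of sheet $k$ or of one of its cores. Summing over the necks of that sheet, we have
\[
|A|(x)\leq C\sum_lq_l(r_l+b_l)^{-n}.
\]
Let $m_0$ be the earliest stage with a neck on this sheet. Then $|t_k|\leq CB_{m_0}$, and~\eqref{eq:sign} gives $1+|x|\leq C(|y|+B_{m_0})$. The sum has three kinds of terms.
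\begin{itemize}
\item A central neck on this sheet belongs to stage $m_0$. It contributes at most $C/(|y|+B_{m_0})\leq C/(1+|x|)$.
\item A tower of stage $m$ whose cap is centred at distance at least $D_m/2$ from $y$ contributes at most $CB_m^{n-1}(|y|+D_m)^{-n}\leq C\tau^m(1+|x|)^{-2}$.
\item At most one tower remains. If $m$ is its stage, then $D_m/2\leq|x|\leq CD_m$. By the last inequality in~\eqref{eq:scales}, it contributes at most
\[
\frac C{\theta_mB_m}\leq C\,\omega(D_m/2)\,D_m^{-a}\leq C\,\omega(|x|)(1+|x|)^{-a}.
\]
\end{itemize}
This completes the proof of Theorem~\ref{th:ex}.

\section{Proper catenoidal-tower examples}\label{sec:vol}

In $\R^3$, a properly embedded connected minimal surface of bounded curvature has an embedded tubular neighbourhood of fixed size. Hence its area growth is at most cubic~\cite{mr2}. See~\cite{cmm} for minimal surfaces with rapid area growth. In higher dimensions, bounded curvature gives no control on the volume at all.

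\begin{theorem}
Let $n\geq3$, let $\omega$ be as in Theorem~\ref{th:ex}, and let $V$ be any positive function. There is a connected, properly embedded minimal hypersurface $\Sigma\subset\R^{n+1}$ which satisfies the curvature bound of Theorem~\ref{th:ex}, and such that ${\rm vol}(\Sigma\cap\{|x|\leq R\})\geq V(R)$ for every integer $R\geq3$.
\end{theorem}

\begin{proof}
The proofs of existence, of~\eqref{eq:order} and of the curvature bound did not use the values $t_k=2^k$. They only used that $t_0=1$ and $0<g_k\leq1$ for $k<0$. Choose these gaps so that $t_k\to-\infty$ as $k\to-\infty$. By~\eqref{eq:order} and~\eqref{eq:low}, the hypersurface is then proper in $\R^{n+1}$. By~\eqref{eq:low} again, each sheet with $k<0$ and $|t_k|\leq R-2$ contains a graph over the unit ball of $\R^n$ that lies in $\{|x|\leq R\}$. It suffices to let $t_k$ diverge slowly enough.
\end{proof}

\section{Hypersurfaces with critical curvature decay}\label{sec:pr}

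We now prove Theorem~\ref{th:pr}. We use the stable Bernstein theorem: for $3\leq n\leq5$, a complete, connected, two-sided, stable minimal hypersurface immersed in $\R^{n+1}$ is a hyperplane~\cite{cl,clms,ma}. The reduction to a half-space is standard, compare~\cite{ro,mr1,am}. We include it for completeness. In this section, constants may depend on the constant in the curvature bound.

Assume that $\Sigma$ is not proper. In particular it is not a hyperplane. Let $p_i$ be any sequence that diverges in $\Sigma$ and converges in $\R^{n+1}$. Passing to a subsequence, we may assume that the intrinsic distance from $p_i$ to the earlier terms tends to infinity.

Since $|A|$ is bounded, a subsequence of $(\Sigma,p_i)$ converges to a complete minimal immersion. Let $L$ be its universal cover. Over each compact domain of $L$, a neighbourhood of $p_i$ is parametrized, for large $i$, as the normal graph of a function $\varphi_i$, and $\varphi_i\to0$ smoothly. Since $\Sigma$ is injectively immersed, $\varphi_i-\varphi_{i+1}$ does not vanish for large $i$. By the Harnack inequality, the normalized differences subconverge to a positive Jacobi field. So $L$ is stable~\cite{fs}, and hence it is a hyperplane.

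If $\Sigma$ met $L$, it would do so transversally at some point, by the Hopf lemma. Near that point it would then meet the graphs of the $\varphi_i$, which is impossible. After a rigid motion, which only changes the constant in the curvature bound, we can therefore assume that $\Sigma\subset\{t>0\}$ and that $p_i$ converges to the origin.

Put $\ell(y)=(1+|y|)^a$ and, for small $\varepsilon>0$,
\[
\mathcal W=\{(y,t)\ |\ 0<t<\varepsilon\ell(y)\}.
\]
Let $(y,t)\in\Sigma\cap\mathcal W$. Follow the geodesic of $\Sigma$ in the direction $-\nabla t$ for a length $\sqrt\varepsilon\,\ell(y)$. Along it we have $t>0$ and $|\nabla^2t|\leq|A|\leq C/\ell(y)$. Taylor's formula gives $|\nabla t|\leq C\sqrt\varepsilon$ at the starting point. We fix $\varepsilon$ so small that $\Sigma\cap\mathcal W$ is locally a graph with slope at most $1$.

We claim that every component of $\Sigma\cap\mathcal W$ is a graph. Otherwise it contains a path from a point $x_0$ to a point $x_1$ vertically below $x_0$. This path projects to a loop in $\R^n$. Lift the loop to $\Sigma$ again, starting at $x_1$. By injectivity the new lift stays strictly below the first one. So it stays in $\mathcal W$, and by completeness it is defined along the whole loop. Iterating, we obtain points $x_0,x_1,x_2,\dots$ on one vertical line, with strictly decreasing positive heights.

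These points diverge in $\Sigma$ and converge in $\R^{n+1}$. By the argument above, a subsequence of $(\Sigma,x_j)$ converges to a hyperplane. This hyperplane is horizontal, since it lies in $\{t\geq0\}$. So for some large $j$, a neighbourhood of $x_j$ is a graph over a ball containing the loop. Then $x_{j+1}=x_j$, a contradiction. The claim is proved.

For large $i$, let the component containing $p_i$ be the graph of $u:\Omega\to\R$. Since $\Sigma$ is complete and has bounded curvature, it is a graph over a ball of uniform radius around each point of this component. It follows that $u$ has boundary values $\varepsilon\ell$ on $\partial\Omega$. The function $u$ solves
\[
{\rm div}(\kappa\nabla u)=0,\qquad \kappa=(1+|\nabla u|^2)^{-1/2}\in[1/\sqrt2,1].
\]
If $\Omega=\R^n$, then $u$ is constant by Moser's Harnack inequality, and $\Sigma$ is a hyperplane. So $\partial\Omega\neq\emptyset$.

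Let $y_*$ be a point of $\partial\Omega$ nearest to the origin, and put $b=\varepsilon\ell(y_*)/2$. Define $f=\min(u,b)$ on $\Omega$. Outside $\Omega$ put $f=b$ and $\kappa=1$. Since $u\geq2b$ on $\partial\Omega$, the function $f$ is constant near $\partial\Omega$. Hence it is a positive weak supersolution of ${\rm div}(\kappa\nabla\,\cdot)$ on all of $\R^n$. It is $1$-Lipschitz, so $f\geq b/2$ on the ball of radius $b/2$ about $y_*$.

By the theorem of Littman, Stampacchia and Weinberger~\cite{lsw}, the Green function of ${\rm div}(\kappa\nabla\,\cdot)$ on $\R^n$ with pole $y_*$ lies between two positive multiples of $|y-y_*|^{2-n}$. The constants depend only on $n$. Comparing $f$ with this function, we get
\[
f(y)\geq c\,\frac{b^{n-1}}{(b+|y-y_*|)^{n-2}} .
\]
By the choice of the exponent $a$, we have $b^{n-1}=(\varepsilon/2)^{n-1}(1+|y_*|)^{n-2}$. Also $b\leq1+|y_*|$. Therefore $u\geq c\,\varepsilon^{n-1}$ on $\Omega\cap\{|y|\leq1\}$, with $c$ independent of the component. This contradicts the convergence of $p_i$ to the origin, and Theorem~\ref{th:pr} is proved.

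\end{document}
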